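\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bbO}{\mathbb O}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbT}{\mathbb T}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\calA}{\mathcal A}
\newcommand{\calB}{\mathcal B}
\newcommand{\calD}{\mathcal D}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\inv}{\operatorname{inv}}
\newcommand{\SU}{\mathrm{SU}(3)}

\title{Delocalization of the height function\\ of four-colourings of the triangular lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the two-component height function of a uniform proper four-colouring of the triangular lattice is delocalized. On infinite cylinders, uniformly in the circumference, its increments along a row have at least logarithmic variance and are not tight. The model is equivalent to Baxter's three-colouring model and to the fully packed loop $O(2)$ model, for which we obtain long loops. The proof uses the cylinder, as does that of Duminil-Copin, Karrila, Manolescu and Oulamara for the six-vertex model, but in a setting where the FKG lattice condition fails. Commuting transfer matrices and a Lieb--Robinson bound take the place of crossing estimates.
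\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Motivation}

In 1970, Baxter~\cite{Bax70} used the Bethe ansatz to compute the entropy of the proper three-colourings of the edges of the hexagonal lattice. This model has several equivalent forms. It describes the proper four-colourings of the triangular lattice, the ground states of the three-state Potts antiferromagnet on the kagome lattice, the flat foldings of the triangular lattice~\cite{DG94}, and the fully packed loop model with loop weight $2$.

These objects are encoded by a height function with values in $\mathbb R^2$. Physicists have long predicted that it is \emph{delocalized}, with logarithmically growing variance, and this prediction underlies their calculation of the critical exponents~\cite{HR92,KH96,MN00}. The question is delicate because the model is believed to sit exactly at its roughening point: fully packed loops should be small for every loop weight $n>2$~\cite{Res91,BN94}. For large $n$ this is a theorem~\cite{DPSS}.

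Much more is known about scalar height functions. Duminil-Copin, Karrila, Manolescu and Oulamara~\cite{DKMO} proved logarithmic delocalization for the isotropic six-vertex model with $1\le\mathbf c\le2$; see~\cite{DKLM,ADHLM} for recent results on its scaling limit. In the loop $O(n)$ model with edge weight $x$, large loops have been exhibited for $n\in[1,2]$ at Nienhuis' critical point~\cite{DGPS} and in further regions~\cite{GM21,CGHP,GL25,GHZ}. For $n=2$ these results cover $1/\sqrt2\le x\le1$. They rest on positive association in a suitable representation, and no such representation is known at the fully packed point $x=\infty$. A general theorem of Aizenman, Goldstein and Lebowitz~\cite{AGL} shows that localization would force translation symmetry to break. It cannot decide the matter, since this is what happens for large $n$.

In this paper we prove delocalization for Baxter's model. To the best of our knowledge, even the unboundedness of the variance was open.

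\subsection{Definitions and main results on the cylinder}

Let $\bbT=\bbZ+e^{i\pi/3}\bbZ$ be the triangular lattice, and call $\bbZ+ke^{i\pi/3}$ its $k$-th \emph{row}. Throughout, $L$ is a positive multiple of $3$. Let $\bbO_L=\bbT/L\bbZ$ be the infinite cylinder, and let $\bbO_{L,M}$ be the subgraph induced by the rows $-M,\dots,M$.

Colour the vertices of $\bbO_{L,M}$ by elements of $(\bbZ/2\bbZ)^2$, with neighbours receiving different colours. Attach to each edge the sum of the colours of its endpoints. This is one of the three non-zero elements, which we name $1,2,3$. The result is a \emph{labelling}: an assignment of labels to edges such that every face sees all three. A labelling comes from a four-colouring if and only if the numbers $n_1,n_2,n_3$ of occurrences of the labels on a row have the same parity, and it then comes from exactly four.

Let $\bbP_{L,M}$ be the law of the labelling of a uniformly chosen proper four-colouring. By Proposition~\ref{prop:row} below, $\bbP_{L,M}$ converges as $M\to\infty$ to a translation-invariant measure $\bbP_L$, under which every row is \emph{balanced}, meaning that $n_1=n_2=n_3$. We write $\bbE_L$ for the expectation.

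Orient the edges in the directions $v_1=1$, $v_2=e^{2i\pi/3}$ and $v_3=e^{4i\pi/3}$, so that each face is cyclically oriented. The \emph{height function} $h:\bbO_L\to\bbC$ is defined, up to a constant, by
\[
h(y)-h(x)=v_\alpha\qquad\text{if the oriented edge $xy$ has label $\alpha$.}
\]
This is consistent around faces because $v_1+v_2+v_3=0$, and around the cylinder because rows are balanced. We also use its integer-valued component $\varphi=\frac23\,h\cdot(v_1-v_2)$, whose increments on edges labelled $1,2,3$ are $+1,-1,0$. Increments are centred, by symmetry between the labels. The \emph{horizontal distance} between two vertices is the distance between their real parts in $\mathbb R/L\bbZ$.

\begin{theorem}[Logarithmic delocalization]\label{thm:var}
There exist $c,d_0>0$ such that for every $L$ and all $x,y\in\bbO_L$ at horizontal distance $d\in[d_0,L/4]$,
\[
\tfrac43\,\bbE_L\big[|h(x)-h(y)|^2\big]\ \ge\ \bbE_L\big[(\varphi(x)-\varphi(y))^2\big]\ \ge\ c\log d .
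\]
\end{theorem}

A large variance could in principle be produced by rare configurations. Our second result excludes this.

\begin{theorem}[Increments are not tight]\label{thm:tight}
We have
\[
\lim_{d\to\infty}\ \sup_{L\ge2d}\ \sup_{q\in\bbZ}\ \bbP_L[\varphi(d)-\varphi(0)=q]=0 .
\]
\end{theorem}

\subsection{Main results for loops and in the plane}

The dual edges that cross an edge labelled $1$ or $2$ form disjoint curves covering all vertices of the hexagonal lattice. They are the level lines of $\varphi$, and we call the finite ones \emph{loops}. A loop can be labelled in two ways, which gives the loop weight $2$.

\begin{corollary}[Long loops]\label{cor:loops}
\begin{enumerate}
\item[(i)] For $x,y$ as in Theorem~\ref{thm:var}, the expected number of loops separating $x$ from $y$ is at least $c\log d$.
\item[(ii)] Let $\bbP$ be any subsequential limit of $\bbP_L$ as $L\to\infty$. Then $\bbP$-almost surely, either every vertex is surrounded by infinitely many loops, or there is an infinite level line.
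\end{enumerate}
\end{corollary}

In~\cite{DKMO}, delocalization is tied to the small cost of an unbalance on the cylinder, and to vertical crossings by level lines. Both have counterparts here. Let $Z^{(p)}_{L,M}$ be the number of labellings of $\bbO_{L,M}$ with $(n_1,n_2,n_3)=(\frac L3+p,\frac L3-p,\frac L3)$ on each row, and set $f_L(p)=\lim_{M}\frac1{2M}\log Z^{(p)}_{L,M}$.

\begin{corollary}[Vanishing cost of an unbalance]\label{cor:free}
There exists $C>0$ such that for all large $L$ and all $M\ge1$,
\[
f_L(1)\ge f_L(0)-\frac C{\log L},\qquad
\bbP_L[\text{some loop meets rows $0$ and $2M$}]\ge\frac1L\,e^{-CM/\log L}.
\]
\end{corollary}

\subsection{Some core ideas of the proof}\label{sec:ideas}

Our argument has parallels with the scheme of~\cite{DKMO}. There, integrability is consulted only on the cylinder, and on a single question: how expensive is an unbalance between up and down arrows? The answer is turned into fluctuations of the balanced model by applying a symmetry of the weights only \emph{between two cuts} of the cylinder, an operation which costs nothing away from the cuts. This leads to an estimate that is uniform in the scale, and the logarithm comes from adding up the scales.

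In~\cite{DKMO} these steps are implemented with a Bethe ansatz estimate of the free energy and with Russo--Seymour--Welsh theory. Neither tool is available to us, and we use no theorem of that paper. Instead, we exhibit operators that carry an unbalance across the two cuts at no cost at all.

Let $V=\bbC^3$, and identify the \emph{words} $s\in\{1,2,3\}^L$ read on a row with the standard basis of $V^{\otimes L}$. The \emph{site} $j\in\bbZ/L\bbZ$ is the edge from $j-1$ to $j$. Let $P$ be the flip of $V\otimes V$, and let $a$ be an auxiliary copy of $V$. Subscripts indicate the factors on which an operator acts. For real $\lambda$, set
\begin{equation}\label{eq:tau}
R(\lambda)=\frac{\lambda+iP}{\lambda+i},\qquad
\tau(\lambda)=\Tr_a\big(R_{aL}(\lambda)\cdots R_{a1}(\lambda)\big).
\end{equation}
The law of a row under $\bbP_L$ is $\Omega(s)^2$, for a common eigenvector $\Omega$ of the operators $\tau(\lambda)$. The increment $\varphi(d)-\varphi(0)$ is the unbalance between the labels $1$ and $2$ on the sites $1,\dots,d$. It corresponds to the diagonal operator
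\[
Q=\sigma_1+\dots+\sigma_d,\qquad\text{where }\sigma=\mathrm{diag}(1,-1,0).
\]

\begin{theorem}[Uniform estimate at one scale]\label{thm:scale}
There exists $d_0$ such that for $d_0\le d\le L/2$ and real $\lambda,\lambda'$,
\begin{align}
\|[Q,\tau(\lambda)]\,\Omega\|^2&\ge\tfrac12\qquad\text{if }|\lambda|\le\tfrac1{32}\log_2d,\label{eq:first}\\
\|[[Q,\tau(\lambda)],\tau(\lambda')]\|&\le\frac{36}{\max\{1,|\lambda-\lambda'|\}}.\label{eq:second}
\end{align}
\end{theorem}

One should think of $|\lambda|$ as the logarithm of a length. We show that $\tau(\lambda)$ is nearly unitary and carries one label across each cut, collecting it from a window of length at most $e^{C(1+|\lambda|)}$. When the two windows are disjoint, a hidden $\SU$ symmetry forces the two labels to differ with positive probability. This gives~\eqref{eq:first}, which plays the role of the annulus circuit estimate of~\cite{DKMO}. The bound~\eqref{eq:second} says that distant scales hardly interact, and replaces their use of monotonicity.

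Several ingredients are borrowed. The connection between the model and the $\mathfrak{sl}_3$ $R$-matrix goes back to Reshetikhin~\cite{Res91}. The identity~\eqref{eq:suth} is Sutherland's~\cite{Sut70}, and the operator $K$ of Section~\ref{sec:local} is the lattice boost of~\cite{Tet82,Tha86}. Asymptotic inversion identities for transfer matrices, in Hilbert--Schmidt norm, appear in~\cite{IMP}. Decomposing height increments over the spectrum of commuting transfer operators is a central tool of~\cite{DKLM}.

\subsection{Further questions}

\paragraph{Upper bound.} The order $\log d$ is predicted to be sharp, with a two-component Gaussian free field as the scaling limit. We prove only the lower bound. We also do not exclude the infinite level lines in Corollary~\ref{cor:loops}.

\paragraph{Other directions and boundary conditions.} Theorem~\ref{thm:var} says nothing about two points on the same vertical line. Averaging $\bbP$ over the rotations of $\bbT$ gives a Gibbs measure for which the bound holds in all directions, but we do not know that $\bbP$ itself is rotation invariant. Planar domains and tori of bounded aspect ratio are not treated.

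\subsection*{Organization of the paper}
Section~\ref{sec:basic} collects the algebraic facts that we need; their proofs are in the appendix. Section~\ref{sec:local} contains the locality estimate, from which Theorem~\ref{thm:scale} is derived in Section~\ref{sec:cuts}. The main results are proved in Section~\ref{sec:sum}.

\section{Basic properties}\label{sec:basic}

\paragraph{Notation.} Norms of operators are operator norms, so that $\|\Tr_aX\|\le3\|X\|$. The matrix units of $V$ are $E_{\alpha\beta}$. For an interval $J=(p,q]$ of at most $L$ sites, a matrix $A$ on $V$ and $g\in\SU$, set
\[
A(J)=\sum_{j\in J}A_j,\qquad g^J=\prod_{j\in J}g_j,\qquad
U_J(\lambda)=R_{aq}(\lambda)\cdots R_{a,p+1}(\lambda).
\]
We abbreviate $U_x=U_{(x-L,x]}$.

\subsection{Commuting transfer matrices}

Since $P=P^*=P^{-1}$, the operator $U_J(\lambda)$ is unitary. Since $P$ commutes with $g\otimes g$ and with $A\otimes1+1\otimes A$,
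\begin{equation}\label{eq:cons}
[U_J,g_ag^J]=0\qquad\text{and}\qquad[U_J,A_a+A(J)]=0 .
\end{equation}
View $U_J$ as a $3\times3$ matrix on the factor $a$. Entries coming from disjoint intervals commute, so $\Tr_a$ is cyclic on such products. In particular, $\tau=\Tr_aU_x$ for every $x$. Finally, let $H=\sum_{j\in\bbZ/L\bbZ}P_{j,j+1}$.

\begin{proposition}\label{prop:alg}
\begin{enumerate}
\item[(i)] For $\lambda\in\bbC$, the operators $r_j=\lambda+iP_{aj}$ satisfy
\begin{equation}\label{eq:suth}
[P_{j,j+1},r_{j+1}r_j]=i(r_{j+1}-r_j).
\end{equation}
Moreover, $\Tr_a(r_L\cdots r_1)$ commutes with $H$ and with every $g^{\otimes L}$.
\item[(ii)] For real $\lambda,\lambda'$, the operator $\tau(\lambda)$ commutes with $\tau(\lambda')$ and $\tau(\lambda')^*$.
\item[(iii)] Let $\lambda\ne\lambda'$ be real, and let $X=\Tr_a(A_aU_x(\lambda))$ and $Y=\Tr_a(B_aU_x(\lambda'))$ with $\|A\|,\|B\|\le1$. Then $\|[X,Y]\|$ and $\|[X^*,Y]\|$ are at most $18/|\lambda-\lambda'|$.
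\end{enumerate}
\end{proposition}

\subsection{The law of a row}

Number the sites of row $k$ by translating those of row $0$ by $ke^{i\pi/3}$. Let $T(s',s)$ be the number of labellings of the strip between two consecutive rows, with word $s$ at the bottom and $s'$ at the top. Let $\inv(s)=\#\{j<k:s_j>s_k\}$, let $S$ be the diagonal operator with entries $(-1)^{\inv(s)}$, and set
\[
t=\Tr_a\big((1-P_{aL})\cdots(1-P_{a1})\big).
\]
Up to a scalar, $t$ is the operator of Proposition~\ref{prop:alg}(i) with $\lambda=-i$. Call a word \emph{admissible} if $n_1,n_2,n_3$ have the same parity.

\begin{lemma}\label{lem:sign}
The operators $T$ and $t$ preserve $(n_1,n_2,n_3)$, and $|t(s',s)|\le T(s',s)$. On the span of the admissible words, $StS=(-1)^LT$.
\end{lemma}

\begin{proposition}\label{prop:row}
There exist $\Lambda>0$ and a unit vector $\Psi$, positive on balanced words and zero elsewhere, with the following properties.
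\begin{enumerate}
\item[(i)] The vector $\Omega=S\Psi$ is fixed by $g^{\otimes L}$ for every $g\in\SU$, and is an eigenvector of every $\tau(\lambda)$.
\item[(ii)] We have $T\Psi=T^*\Psi=\Lambda\Psi$. On the orthogonal complement of $\Psi$ in the span of the admissible words, $T$ has norm strictly less than $\Lambda$.
\item[(iii)] The measures $\bbP_{L,M}$ converge to a measure $\bbP_L$. Under $\bbP_L$, a labelling of $n\ge0$ consecutive strips, with bottom and top words $s$ and $s'$, has probability $\Lambda^{-n}\Psi(s)\Psi(s')$.
\end{enumerate}
\end{proposition}

Taking $n=0$ gives, for every function $F$,
\begin{equation}\label{eq:law}
\bbE_L\big[F(\varphi(d)-\varphi(0))\big]=\langle\Omega,F(Q)\Omega\rangle .
\end{equation}

\section{Locality}\label{sec:local}

\subsection{The main locality result}

For an interval $J$ and a matrix $A$ on $V$, define
\[
\pi_J^\lambda(A)=\tfrac13\Tr_a\big(U_J(\lambda)^*A_aU_J(\lambda)\big).
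\]
This operator acts on the sites of $J$ only, and the map $\pi_J^\lambda$ is unital and completely positive. The next result says that the label leaving a long interval in the auxiliary space is determined by the interval, and not by the label that entered it.

\begin{proposition}[Locality]\label{prop:local}
If $J$ has $\ell\ge4$ sites and $|\lambda|\le\frac1{32}\log_2\ell$, then
\[
\|A_aU_J(\lambda)-U_J(\lambda)\pi_J^\lambda(A)\|\le16\cdot2^{-\sqrt\ell/2}\,\|A\| .
\]
\end{proposition}

We will regard $\lambda$ as the time of an evolution whose speed grows linearly with the position. The following variant of the Lieb--Robinson bound~\cite{LR} controls such evolutions. Consider copies of $V$ at \emph{positions} $1,\dots,\ell+1$, and let $\calA_m$ be the algebra of operators acting on the first $m$ positions.

\begin{lemma}\label{lem:LR}
Let $G(z)=\sum_{k=1}^\ell G_k(z)$, where $G_k(z)$ is self-adjoint, is continuous in $z\in\mathbb R$, acts on positions $k$ and $k+1$, and has norm at most $k$. Suppose that $X'=i[G,X]$, that $X(z_0)\in\calA_m$ with $2m\le\ell$, and that $\|X(z_0)\|\le1$. If $|z-z_0|\le\frac1{16}$, there exists $Y\in\calA_{2m}$ with $\|Y\|\le1$ and $\|X(z)-Y\|\le2^{1-m}$.
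\end{lemma}

We first deduce the proposition from the lemma.

\begin{proof}[Proof of Proposition~\ref{prop:local}]
Assume that $J=(0,\ell]$ and $\|A\|=1$. Let $W=r_\ell\cdots r_1$, and let $W^{(j)}$ be this product with the factor $r_j$ removed. The derivative in $\lambda$ is $W'=\sum_jW^{(j)}$, and~\eqref{eq:suth} gives $[P_{j,j+1},W]=i(W^{(j)}-W^{(j+1)})$. Set
\[
K=\sum_{j=1}^{\ell-1}(\ell-j)P_{j,j+1}.
\]
Summation by parts yields $[K,W]=i(\ell W^{(1)}-W')$. Moreover,
\[
W^{(1)}=Wr_1^{-1}=W\,\frac{\lambda-iP_{a1}}{1+\lambda^2}.
\]
Hence $U=U_J=(\lambda+i)^{-\ell}W$ satisfies
\[
U'=iKU-iUG+\frac{i\ell}{1+\lambda^2}\,U,\qquad\text{where }
G(\lambda)=K+\frac{\ell}{1+\lambda^2}P_{a1}.
\]
As $K$ commutes with $A_a$, the operator $X=U^*A_aU$ solves $X'=i[G,X]$. As $U(0)=P_{a\ell}\cdots P_{a1}$, we have $X(0)=A_\ell$.

Give the site $j$ the position $\ell+1-j$, and give $a$ the position $\ell+1$. Then $G$ is as in Lemma~\ref{lem:LR}, and $X(0)\in\calA_m$ for $m=\lfloor\sqrt\ell/2\rfloor\ge1$. Let $k=\lceil16|\lambda|\rceil$, so that $2^k\le2\sqrt\ell$ and $2^km\le\ell$. Split the time from $0$ to $\lambda$ into $k$ equal steps. Apply the lemma at each step, restarting from the operator $Y$ provided by the previous one. The evolution is isometric, so the errors add up, and
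\[
\operatorname{dist}(X(\lambda),\calA_\ell)\le\sum_{j\ge0}2^{1-2^jm}\le4\cdot2^{-m}\le8\cdot2^{-\sqrt\ell/2}.
\]
The map $\frac13\Tr_a$ is a contraction which fixes $\calA_\ell$. Thus $\|X(\lambda)-\pi_J^\lambda(A)\|$ is at most twice this distance. Multiplying on the left by $U$ concludes the proof.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:LR}}

We may assume that $z\ge z_0$. Let $\varepsilon_k(z)$ be the supremum of $\|[X(z),B]\|$ over operators $B$ of norm at most $1$ acting on the positions larger than $k$. Then $\varepsilon_k\le2$ and $\|[G_k,X]\|\le k\varepsilon_{k-1}$.

Fix $m<k\le2m$. The evolution generated by $G-G_k$ preserves $\calA_k$. By Duhamel's formula, $X(z)$ therefore differs from an element of $\calA_k$ by at most $\int_{z_0}^z\|[G_k,X]\|$. It follows that
\[
\varepsilon_k(z)\le2k\int_{z_0}^z\varepsilon_{k-1}(w)\,dw .
\]
Iterating from $k=2m$ down to $k=m+1$, we get
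\[
\varepsilon_{2m}(z)\le2\binom{2m}{m}\big(2(z-z_0)\big)^m\le2^{1-m}.
\]
Let $Y$ be the Haar average of $BX(z)B^*$ over the unitaries $B$ acting on the positions larger than $2m$. Then $Y\in\calA_{2m}$, $\|Y\|\le1$ and $\|X(z)-Y\|\le\varepsilon_{2m}(z)$. \qed

\section{From transfer matrices to the estimate at one scale}\label{sec:cuts}

\paragraph{The setup.} Fix $d\le L/2$, and cut the row at the vertices $0$ and $d$. Set $I=(0,d]$, $I^c=(d-L,0]$ and $I^-=(-d,0]\subset I^c$. Define a linear map on the operators of $V\otimes V$ by
\[
\Phi_\lambda(A\otimes B)=\pi^\lambda_{I^-}(A)\,\pi^\lambda_I(B).
\]
Since $I^-$ and $I$ are disjoint, $\Phi_\lambda$ is a tensor product of unital completely positive maps. It is thus a contraction which preserves adjoints and operator inequalities.

We write $X\approx Y$ if $\|X-Y\|\to0$ as $d\to\infty$. Convergence is always uniform in $L\ge2d$, in $|\lambda|\le\frac1{32}\log_2d$, and in matrices of bounded norm on $V$ or $V\otimes V$. The parameter $\lambda$ is often omitted.

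\subsection{Applying a symmetry between two cuts}

\begin{proposition}\label{prop:cuts}
For matrices $A$ on $V$ and $X,Y$ on $V\otimes V$, for $g\in\SU$ and for every $x$,
\begin{align}
\tau^*\tau&\approx1,\label{eq:unit}\\
\Tr_a(A_aU_x)&\approx\tau\,\pi_{(x-d,x]}(A),\label{eq:ins}\\
\Phi(X)\Phi(Y)&\approx\Phi(XY),\label{eq:mult}\\
g^I\tau&\approx\tau\,\Phi(g\otimes g^{-1})\,g^I,\label{eq:group}\\
[A(I),\tau]&=\Tr_a(A_aU_0)-\Tr_a(A_aU_d)\approx\tau\,\Phi(A\otimes1-1\otimes A).\label{eq:lie}
\end{align}
\end{proposition}

\begin{proof}
Let $J=(x-d,x]$, and let $J'\supset J$ be an interval which also ends at $x$. Then $U_{J'}=U_JU_{J'\setminus J}$, and the last factor commutes with $\pi_J(A)$. Proposition~\ref{prop:local} gives
\begin{equation}\label{eq:inter}
A_aU_{J'}\approx U_{J'}\,\pi_J(A).
\end{equation}
Taking $J'=(x-L,x]$ and the trace over $a$ proves~\eqref{eq:ins}.

For~\eqref{eq:unit}, let $U_{\alpha\beta}$ be the entries of $U=U_x$. The $(\alpha,\beta)$ entry of $U^*(E_{\alpha\beta})_aU$ is $(U_{\alpha\alpha})^*U_{\beta\beta}$. By~\eqref{eq:inter}, it is close to $\delta_{\alpha\beta}\,\pi_J(E_{\alpha\beta})$. Summing over $\alpha$ and $\beta$ gives $\tau^*\tau\approx\pi_J(1)=1$.

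Next, $U_J\pi_J(AB)\approx A_aB_aU_J\approx A_aU_J\pi_J(B)\approx U_J\pi_J(A)\pi_J(B)$. As $U_J$ is unitary, \eqref{eq:mult} follows by expanding $X$ and $Y$ in products of matrix units.

Finally, write $\tau=\Tr_a(U_IU_{I^c})$. By~\eqref{eq:cons} and then~\eqref{eq:inter},
\[
g^I\tau=\Tr_a\big(g_a^{-1}U_I\,g_aU_{I^c}\big)g^I
\approx\Tr_a\big(U_I\pi_I(g^{-1})\,U_{I^c}\pi_{I^-}(g)\big)g^I .
\]
Since $\pi_I(g^{-1})$ commutes with $U_{I^c}$, this is~\eqref{eq:group}. Similarly, $[A(I),U_I]=U_IA_a-A_aU_I$ and cyclicity give the equality in~\eqref{eq:lie}. The approximation then follows from~\eqref{eq:ins}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:scale}}

Recall that $Q=\sigma(I)$. The equality in~\eqref{eq:lie} and Proposition~\ref{prop:alg}(iii) bound the left-hand side of~\eqref{eq:second} by $36/|\lambda-\lambda'|$. It is also at most $36$, because $\|[Q,\tau]\|\le6$ and $\|\tau\|\le3$. This proves~\eqref{eq:second}.

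For~\eqref{eq:first}, consider the Hermitian form $q(A)=\|[A(I),\tau]\Omega\|^2$. It depends only on the traceless part of $A$. It is invariant under conjugation by $\SU$, since $g^{\otimes L}$ fixes $\Omega$ and commutes with $\tau$. The traceless matrices form an irreducible representation of dimension $8$. By Schur's lemma, there is $\kappa\ge0$ such that $q(A)=\kappa\Tr(A^*A)$ for traceless $A$. Hence
\[
q(\sigma)=2\kappa=\tfrac14\sum_{\alpha,\beta}q(E_{\alpha\beta}).
\]
The matrices $D_{\alpha\beta}=E_{\alpha\beta}\otimes1-1\otimes E_{\alpha\beta}$ satisfy
\[
\sum_{\alpha,\beta}D_{\alpha\beta}^*D_{\alpha\beta}=6-2P\ge4 .
\]
Using~\eqref{eq:lie}, \eqref{eq:unit} and~\eqref{eq:mult} in turn, we obtain
\[
\sum_{\alpha,\beta}q(E_{\alpha\beta})\approx\sum_{\alpha,\beta}\|\Phi(D_{\alpha\beta})\Omega\|^2\approx\langle\Omega,\Phi(6-2P)\Omega\rangle\ge4 .
\]
Thus $q(\sigma)\ge\frac12$ once $d$ is larger than an absolute constant. \qed

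\section{Summing over scales}\label{sec:sum}

\subsection{Proof of Theorem~\ref{thm:var}}

Let $d\le L/2$ be large, and set $n=\lfloor\frac1{32}\log_2d\rfloor$ and $\xi=Q\Omega$. For $1\le j\le n$, let $\Delta_j=\tau(j)-\langle\Omega,\tau(j)\Omega\rangle$. Since $\Delta_j\Omega=0$,
\[
\Delta_j\xi=[\tau(j),Q]\Omega\qquad\text{and}\qquad\Delta_k\Delta_j\xi=[\tau(k),[\tau(j),Q]]\Omega .
\]
Set $F=\sum_{j=1}^n\Delta_j^*\Delta_j$. By~\eqref{eq:first}, $\langle\xi,F\xi\rangle\ge n/2$. By Proposition~\ref{prop:alg}(ii), the operators $\Delta_j$ and their adjoints all commute. Therefore~\eqref{eq:second} gives
\[
\|F\xi\|^2=\sum_{j,k}\|\Delta_k\Delta_j\xi\|^2\le\sum_{j,k}\frac{36^2}{\max\{1,|j-k|\}^2}\le5\cdot36^2\,n .
\]
The Cauchy--Schwarz inequality and~\eqref{eq:law} now yield
\begin{equation}\label{eq:rowvar}
\bbE_L\big[(\varphi(d)-\varphi(0))^2\big]=\|\xi\|^2\ge\frac{\langle\xi,F\xi\rangle^2}{\|F\xi\|^2}\ge c\log d .
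\end{equation}

Now let $x,y$ be at horizontal distance $d\le L/4$, and let $y'$ be the mirror image of $y$ in the vertical line through $x$. This reflection preserves $\bbP_L$ and reverses the orientation of all edges. Hence $|\varphi(x)-\varphi(y)|$ and $|\varphi(x)-\varphi(y')|$ have the same law, and
\[
\bbE_L\big[(\varphi(y)-\varphi(y'))^2\big]\le4\,\bbE_L\big[(\varphi(x)-\varphi(y))^2\big].
\]
The vertices $y$ and $y'$ lie on one row at distance $2d\le L/2$, so~\eqref{eq:rowvar} applies to the left-hand side. The comparison with $h$ follows from $|v_1-v_2|^2=3$. \qed

\subsection{Proof of Theorem~\ref{thm:tight}}

Fix $\theta\in(0,\pi)$. For $g\in\SU$, let $B(g)=\frac12(1+g\otimes g^{-1})$. Each scale will insert one such contraction into the characteristic function of the increment. The following lemma shows that these factors cannot all be ineffective.

\begin{lemma}\label{lem:trans}
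For every $m$, there exist $\rho<1$ and conjugates $g_1,\dots,g_m$ of $e^{i\theta\sigma}$ in $\SU$ such that $\|B(g_p)^*B(g_{p'})\|\le\rho$ for all $p\ne p'$.
\end{lemma}

We first use the lemma to prove the theorem.

\begin{proof}[Proof of Theorem~\ref{thm:tight}]
Let $\chi=\bbE_L[e^{i\theta(\varphi(d)-\varphi(0))}]$. By Fourier inversion and dominated convergence, it suffices to prove that $\chi\approx0$ for each fixed $\theta\in(0,\pi)$. By~\eqref{eq:law} and the invariance of $\Omega$,
\[
\chi=\langle\Omega,g^I\Omega\rangle\qquad\text{for every conjugate $g$ of }e^{i\theta\sigma}.
\]

Fix $m$ and $n$, which will not depend on $d$. For $1\le j\le n$, set $\lambda_j=\frac{j}{32n}\log_2d$, and write $\tau_j=\tau(\lambda_j)$ and $\Phi_j=\Phi_{\lambda_j}$. We claim that for $j\ne k$,
\begin{equation}\label{eq:comm}
[\Phi_j(X),\tau_k]\approx0\qquad\text{and}\qquad[\Phi_j(X),\Phi_k(Y)]\approx0 .
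\end{equation}
Indeed, $\pi_{(x-d,x]}(A)\approx\tau^*\Tr_a(A_aU_x)$ by~\eqref{eq:unit} and~\eqref{eq:ins}. As $|\lambda_j-\lambda_k|\to\infty$, Proposition~\ref{prop:alg}(iii) shows that $\pi^{\lambda_j}_J(A)$ asymptotically commutes with $\tau_k$ and with $\pi_J^{\lambda_k}(A')$, for $J\in\{I,I^-\}$. Operators on $I$ and on $I^-$ commute exactly, and~\eqref{eq:comm} follows.

For a conjugate $g$ of $e^{i\theta\sigma}$, let $N_j(g)=\Phi_1(B(g))\cdots\Phi_j(B(g))$, with $N_0=1$. These operators are contractions. By~\eqref{eq:unit}, the eigenvalue of $\tau_j$ on $\Omega$ has modulus close to $1$. Using~\eqref{eq:group}, \eqref{eq:comm} and~\eqref{eq:unit}, we get
\[
\langle\Omega,N_{j-1}g^I\Omega\rangle\approx\langle\Omega,\tau_j^*N_{j-1}g^I\tau_j\Omega\rangle\approx\langle\Omega,N_{j-1}\Phi_j(g\otimes g^{-1})g^I\Omega\rangle .
\]
The average of the first and last expressions is $\langle\Omega,N_jg^I\Omega\rangle$. By induction, $\chi\approx\langle\Omega,N_n(g)g^I\Omega\rangle$, so that $|\chi|\le\|N_n(g)^*\Omega\|+o(1)$.

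Apply this to the conjugates given by Lemma~\ref{lem:trans}, and write $C_p=N_n(g_p)$. We find
\[
m|\chi|^2\le\Big\|\sum_{p=1}^mC_pC_p^*\Big\|+o(1)\le1+m\max_{p\ne p'}\|C_p^*C_{p'}\|+o(1).
\]
The second inequality holds because $\sum_pC_pC_p^*$ has the same norm as the block matrix $(C_p^*C_{p'})_{p,p'}$. By~\eqref{eq:comm} and~\eqref{eq:mult},
\[
C_p^*C_{p'}\approx\prod_{j=1}^n\Phi_j\big(B(g_p)^*B(g_{p'})\big),
\]
and the product has norm at most $\rho^n$ if $p\ne p'$. Therefore
\[
\limsup_{d\to\infty}\ \sup_{L\ge2d}|\chi|^2\le\frac1m+\rho^n .
\]
Letting $n$ and then $m$ tend to infinity concludes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:trans}]
Let $g=ue^{i\theta\sigma}u^{-1}$ with $u\in\SU$. The eigenvalues of $g$ are distinct. Hence the normal operator $B(g)$ is the identity on
\[
\calD_u=\operatorname{span}\{ue_\alpha\otimes ue_\alpha:\alpha=1,2,3\}
\]
and a strict contraction on the orthogonal complement. If $g'$ corresponds to $u'$ and $\|B(g)^*B(g')w\|=\|w\|$, then $w\in\calD_u\cap\calD_{u'}$. It thus suffices to find $u_1,\dots,u_m$ whose spaces $\calD_{u_p}$ pairwise intersect trivially.

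We have $\calD_u\cap\calD_1=\{0\}$ whenever the $3\times3$ matrix with rows
\[
(u_{2\alpha}u_{3\alpha},\ u_{1\alpha}u_{3\alpha},\ u_{1\alpha}u_{2\alpha}),\qquad\alpha=1,2,3,
\]
is invertible. If $u_{\beta\alpha}$ is proportional to $\zeta^{\alpha\beta}$ with $\zeta=e^{2i\pi/3}$, these rows are proportional to $(\zeta^{2\alpha},\zeta^\alpha,1)$, and the matrix is invertible. Its determinant is therefore a non-zero real-analytic function on the connected group $\SU$, and vanishes only on a Haar-null set. Independent Haar-distributed $u_1,\dots,u_m$ almost surely have the required property.
\end{proof}

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary~\ref{cor:loops}]
Consider the labelling induced by a proper three-colouring of the vertices of $\bbO_L$. Its rows are balanced and all its level lines are hexagons. By Proposition~\ref{prop:row}, $\bbP_L$ is mixing under vertical translations, and gives positive probability to seeing this pattern on five consecutive rows. The pattern thus appears infinitely often in both directions, and all level lines are almost surely finite.

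The function $\varphi$ jumps by $+1$ or $-1$ across each loop. Exchanging the labels $1$ and $2$ along a loop reverses this sign, and preserves probabilities by Proposition~\ref{prop:row}(iii). Given the loops, the signs are therefore independent and uniform. Since $\varphi(x)-\varphi(y)$ is a signed sum over the loops separating $x$ from $y$, its variance is the expected number of such loops. This proves~(i).

For~(ii), let $\mathcal E$ be the complement of the event in the statement. On $\mathcal E$, all level lines are finite and some vertex is surrounded by finitely many of them. The same is then true of every vertex. On $\mathcal E$, let $\tilde\varphi(x)$ be the sum of the inward jumps of $\varphi$ across the loops surrounding $x$. This function has the same increments as $\varphi$. If $\bbP[\mathcal E]>0$, choose $k$ with $\bbP[\mathcal E,\,|\tilde\varphi(0)|>k]\le\frac14\bbP[\mathcal E]$. By translation invariance,
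\[
\bbP[|\varphi(d)-\varphi(0)|\le2k]\ge\tfrac12\bbP[\mathcal E]\qquad\text{for all }d .
\]
The event on the left is local, so this contradicts Theorem~\ref{thm:tight}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:free}]
Let $d=\lfloor L/2\rfloor$, and let $Q_k$ be the increment of $\varphi$ along the vertical translate of $I$ to row $2k$. By~\eqref{eq:rowvar}, $v=\bbE_L[Q_0^2]\ge c\log L$ for large $L$.

Two consecutive strips are mirror images of each other, so the transfer matrix between vertically aligned copies of a row at distance two is $T^*T$. Also, $\Psi$ is invariant under cyclic shifts, as $\bbP_L$ is. Hence
\[
\bbE_L[Q_0Q_M]=\langle Q\Psi,(T^*T/\Lambda^2)^MQ\Psi\rangle=v\int_0^1z^M\,d\nu(z)
\]
for a probability measure $\nu$. Since $|Q_0-Q_1|\le4$, we have $\int z\,d\nu\ge1-8/v$. By Jensen's inequality, $\bbE_L[Q_0Q_M]\ge v(1-8/v)^M$.

Now average over the signs of the loops. Only loops meeting both rows contribute to $\bbE_L[Q_0Q_M]$. There are at most $L$ of them, and each contributes at most $1$. This proves the crossing estimate.

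For the free energy, $Z^{(p)}_{L,M}$ is the sum of the entries of $(T^*T)^M$ over the words with unbalance $p$. Thus $e^{f_L(p)}$ is the norm of $T$ on these words, and $e^{f_L(0)}=\Lambda$. The vector $E_{12}(I)\Omega$ is supported on words with $p=1$. Lemma~\ref{lem:sign} and Schur's lemma, used as in the proof of Theorem~\ref{thm:scale}, give
\[
e^{2f_L(1)}\ge\frac{\|tE_{12}(I)\Omega\|^2}{\|E_{12}(I)\Omega\|^2}=\frac{\|tQ\Omega\|^2}{\|Q\Omega\|^2}=\Lambda^2\int z\,d\nu\ge\Lambda^2(1-8/v).\qedhere
\]
\end{proof}

\appendix
\section{Proofs of the statements in Section~\ref{sec:basic}}

\subsection{Proof of Proposition~\ref{prop:alg}}

These identities are standard, and we include the computations for completeness.

(i) Let $X=P_{a,j+1}$, $Y=P_{aj}$ and $Z=P_{j,j+1}$. Then $r_{j+1}r_j=\lambda^2+i\lambda(X+Y)-XY$. The operator $Z$ commutes with $X+Y$, while $ZXY=X$ and $XYZ=Y$. The commutator in~\eqref{eq:suth} is thus $Y-X=i(r_{j+1}-r_j)$.

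Let $w^{(j)}$ be $\Tr_a(r_L\cdots r_1)$ with the factor $r_j$ removed. By~\eqref{eq:suth} and cyclicity, the commutator of $P_{j,j+1}$ with $\Tr_a(r_L\cdots r_1)$ is $i(w^{(j)}-w^{(j+1)})$, for every $j\in\bbZ/L\bbZ$. These terms sum to zero. Commutation with $g^{\otimes L}$ holds because $r_L\cdots r_1$ commutes with $g_ag^{\otimes L}$.

(ii) Let $b$ be a second auxiliary space and let $\mu=\lambda-\lambda'\ne0$. Write $U$ for $U_x(\lambda)$ built with $a$, and $U'$ for $U_x(\lambda')$ built with $b$. The Yang--Baxter equation~\cite{Yang} states that
\[
R_{ab}(\mu)R_{aj}(\lambda)R_{bj}(\lambda')=R_{bj}(\lambda')R_{aj}(\lambda)R_{ab}(\mu).
\]
Applying it at every site gives
\begin{equation}\label{eq:RTT}
(\mu+iP_{ab})\,UU'=U'U\,(\mu+iP_{ab}).
\end{equation}
Since $\mu+iP_{ab}$ is invertible, tracing over $a$ and $b$ shows that $[\tau(\lambda),\tau(\lambda')]=0$.

Let $N=(U')^*=(U')^{-1}$. Then~\eqref{eq:RTT} becomes $N(\mu+iP_{ab})U=U(\mu+iP_{ab})N$. Set $D=\sum_{\alpha,\beta}[N_{\alpha\beta},U_{\beta\alpha}]$. Trace this identity over $a$ and $b$, with and without an additional factor $P_{ab}$. We obtain
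\[
(\mu+3i)D=0\qquad\text{and}\qquad\mu[\tau(\lambda')^*,\tau(\lambda)]+iD=0 .
\]
Thus $\tau(\lambda)$ commutes with $\tau(\lambda')^*$. The case $\lambda=\lambda'$ follows by continuity.

(iii) By~\eqref{eq:RTT} and unitarity, $\|[U,U']\|\le2/|\mu|$. The same bound holds for $[U^*,U']=-U^*[U,U']U^*$. It remains to note that
\[
[X,Y]=\Tr_{ab}\big(A_aB_b[U,U']\big)\qquad\text{and}\qquad[X^*,Y]=\Tr_{ab}\big(A_a^*B_b[U^*,U']\big),
\]
and that $\Tr_{ab}$ has norm $9$. \qed

\subsection{Proof of Lemma~\ref{lem:sign}}

Divide a strip into $L$ rhombi. The $j$-th rhombus has labels $s_j$ at the bottom, $s_j'$ at the top, $\alpha_j$ on the left and $\alpha_{j+1}$ on the right, with $\alpha_{L+1}=\alpha_1$. Its diagonal can be labelled, in a unique way, exactly when $\alpha_j\ne s_j$ and $(\alpha_{j+1},s'_j)$ equals $(\alpha_j,s_j)$ or $(s_j,\alpha_j)$. Call the first case a \emph{crossing}. These two cases are the non-zero entries of $1-P$, which are $+1$ and $-1$ respectively. So $t(s',s)$ counts the same labellings as $T(s',s)$, each with sign $(-1)^{L-k}$, where $k$ is the number of crossings.

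Follow the word $s_1'\cdots s_{j-1}'\,\alpha_j\,s_j\cdots s_L$ as $j$ runs from $1$ to $L+1$. A crossing swaps two adjacent distinct letters, and the other case changes nothing. Hence $s'$ is a rearrangement of $s$, and modulo $2$,
\[
k\equiv\inv(\alpha_1s)+\inv(s'\alpha_1)=\inv(s)+\inv(s')+L-n_{\alpha_1}.
\]
For an admissible word, $n_{\alpha_1}\equiv L$. The sign is then $(-1)^{L+\inv(s)+\inv(s')}$. \qed

\subsection{Proof of Proposition~\ref{prop:row}}

Let $\calB$ be the span of the balanced words. It is the zero weight space of $\SU$ in $V^{\otimes L}$.

\paragraph{Proof of (i).} We follow the argument of Lieb and Mattis~\cite{LM}. Swapping distinct letters at sites $j$ and $j+1$ changes the parity of $\inv$. On balanced words this also holds for the sites $L$ and $1$, because moving a letter from one end of the word to the other changes $\inv$ by $2L/3\equiv0$ modulo $2$. Thus $SHS$ has non-positive off-diagonal entries on $\calB$, and it is irreducible there. By the Perron--Frobenius theorem, its lowest eigenvalue on $\calB$ is simple, with a positive unit eigenvector $\Psi$.

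Any operator which preserves $\calB$ and commutes with $H$ has $\Omega=S\Psi$ as an eigenvector. This applies to $\tau(\lambda)$, $t$ and $t^*$ by Proposition~\ref{prop:alg}(i). It also applies to the orthogonal projection on the $\SU$-invariant vectors. So $\Omega$ is either invariant or orthogonal to all invariant vectors.

Let $\epsilon\in V^{\otimes3}$ be the antisymmetric tensor. The vector $\epsilon^{\otimes L/3}$ is invariant, and is supported on concatenations of permutations of $123$. Any two blocks of such a word produce exactly three inversions between them. Hence all non-zero entries of $S\epsilon^{\otimes L/3}$ are equal, and $\langle\Omega,\epsilon^{\otimes L/3}\rangle\ne0$. It follows that $\Omega$ is invariant.

\paragraph{Proof of (ii).} By the above and Lemma~\ref{lem:sign}, $T\Psi=T^*\Psi=\Lambda\Psi$ with $\Lambda=\langle\Psi,T\Psi\rangle$. Call $s'$ a \emph{successor} of $s$ if $T(s',s)>0$. The word $s^\circ=123\,123\cdots123$ has the successor $s'_j=s^\circ_{j-1}$, obtained with $\alpha_j=s^\circ_{j-1}$. In particular, $\Lambda>0$.

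Join two balanced words if they have a common successor. The matrix $T^*T$ is non-negative and has the positive eigenvector $\Psi$. By Perron--Frobenius, its largest eigenvalue on $\calB$ is $\Lambda^2$, and the eigenspace consists of the products of $\Psi$ with functions that are constant on connected components.

Let $\mathcal C$ be the component of $s^\circ$. It contains every word obtained from $s^\circ$ by swapping the letters at $j$ and $j+1$. Indeed, such a word still has the successor $s'$: replace $\alpha_{j+1}$ by $s^\circ_{j+1}$ and keep the other $\alpha_k$.

Let $w=\Psi\mathbf 1_{\mathcal C^c}$. Since $SHS$ commutes with $T^*T$ on $\calB$, the vector $SHSw$ lies in the top eigenspace. It vanishes at $s^\circ$ by the previous paragraph, and therefore on all of $\mathcal C$. The off-diagonal entries of $SHS$ have a common sign, so no swap of adjacent letters leads out of $\mathcal C$. Thus $\mathcal C$ contains all balanced words, and the eigenvalue $\Lambda^2$ is simple on $\calB$.

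Suppose that $t^*t$ had an eigenvalue at least $\Lambda^2$ on the orthogonal complement of $\Omega$ in $V^{\otimes L}$. The eigenspace would be a representation of $\SU$ on which the centre acts trivially, because $3$ divides $L$. Every such representation has a non-zero vector of weight zero. That vector would lie in $\calB$ and be orthogonal to $\Omega$, contradicting what we just proved. Lemma~\ref{lem:sign} now gives~(ii).

\paragraph{Proof of (iii).} Let $\mathbf 1$ be the indicator of the admissible words. Under $\bbP_{L,M}$, a labelling of the strips between rows $k$ and $k+n$, with end words $s$ and $s'$, has probability
\[
\frac{(T^{M+k}\mathbf 1)(s)\,\big((T^*)^{M-k-n}\mathbf 1\big)(s')}{\langle\mathbf 1,T^{2M}\mathbf 1\rangle}.
\]
By~(ii), and since $\langle\mathbf 1,\Psi\rangle>0$, this converges to $\Lambda^{-n}\Psi(s)\Psi(s')$. \qed

\end{document}
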